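\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\bX}{\overline{X}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Fr}{\mathrm{Fr}}
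\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\st}{\mathsf{t}}

\title[Euler systems in all regular weights]{Euler systems for conjugate-symplectic Galois representations of any dimension and regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be an irreducible, automorphic, conjugate-symplectic representation of the Galois group of a CM field, of dimension $n\geq2$ and with distinct Hodge--Tate weights. We define a space of Theta classes in its Selmer group, and show that each of them is the base of an Euler system in the sense of Jetchev--Nekov\'a\v{r}--Skinner. Disegni treated even $n$ and minimal weights, under further hypotheses which we do not need. We also prove that in every dimension there are infinitely many $\rho$ with a nonzero Theta class.
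\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kolyvagin's bound for the Selmer group of an elliptic curve rests on the fact that Heegner points vary over ring class fields, with traces given by Euler factors. Jetchev, Nekov\'a\v{r} and Skinner have found a version of his argument for conjugate-symplectic representations of any dimension over a CM field. Its input is called a JNS Euler system.

Disegni \cite{Dis} builds such a system from Kudla's special cycles, for automorphic representations of dimension $n=2r$ with Hodge--Tate weights $-r,\dots,r-1$. He assumes the modularity of a generating series and a description of the cohomology of unitary Shimura varieties. He also excludes imaginary quadratic fields when $n>2$, and imposes a crystalline or supercuspidal condition at the ordinary places. We treat all dimensions $n\geq 2$ and all regular weights, with none of these assumptions.

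\subsection{Main results}
Let $E$ be a CM field with maximal totally real subfield $F$ and complex conjugation $\mathrm c$. Fix a prime $p$ and an isomorphism $\Qpb\cong\bC$. Let $n\geq2$, and let $\rho\colon G_E\to\GL_n(\Qpb)$ be an irreducible representation such that:
\begin{enumerate}
\item $\rho^{\mathrm c}\cong\rho^*(1)$;
\item at each $\tau\colon E\to\Qpb$, it has distinct Hodge--Tate weights $h_{\tau,1}>\dots>h_{\tau,n}$ (the cyclotomic character has weight $-1$);
\item it is attached to a regular algebraic cuspidal automorphic representation of $\GL_n(\A_E)$.
\end{enumerate}
The duality in (1) is then conjugate-symplectic \cite{BC}.

Let $\sM_1$ be the set of places $v\nmid p$ of $F$ that split in $E$ and at which $\rho$ is unramified. Label the places above each of them as $w,\bar w$ in any way. Let $\wp$ be a set of split $p$-adic places at which $\rho$ is \emph{Panchishkin-ordinary}: for $w\mid v\in\wp$, there is a subrepresentation $\rho_w^+\subset\rho_w$ with negative Hodge--Tate weights whose quotient $\rho_w^-$ has non-negative ones. We call $v$ \emph{exceptional} if $\gamma(s,\WD(\rho_w^+))$ has a pole at $s=0$ for some $w\mid v$. By purity, this does not happen if $\rho_w$ is potentially crystalline.

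Let $\sM[\wp]$ be the set of products of distinct primes in $\sM_1$ and arbitrary powers of primes in $\wp$. Let $E[m]$ be the ring class fields (\S\ref{setup}), with $E[0]=E$. Put $P_w(Y)=\det(1-Y\Fr_w\mid\rho^*(1))$, where $\Fr_w$ is a geometric Frobenius. A \emph{JNS Euler system} is a family
\[c_m\in H^1_f(E[m],\rho),\qquad m\in\sM[\wp]\cup\{0\},\]
all coming from the cohomology of one stable lattice in $\rho$, such that $\Tr_{E[1]/E}c_1=c_0$ and, for $m\neq0$,
\begin{equation}\label{NR}
\Tr_{E[mv]/E[m]}c_{mv}=\begin{cases}P_{\bar w}(\Fr_{\bar w})\,c_m&\text{if }v\in\sM_1,\ v\nmid m,\\ c_m&\text{if }v\in\wp.\end{cases}
\end{equation}
In Definition \ref{def} we introduce a subspace $H^1_\Theta(E,\rho)\subset H^1_f(E,\rho)$ of \emph{Theta classes}. It does not depend on $\wp$.

\begin{theoA}\label{A}
Let $\rho$ satisfy (1)--(3), and suppose that no place in $\wp$ is exceptional. Then every element of $H^1_\Theta(E,\rho)$ is the class $c_0$ of a JNS Euler system.

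If $n=2r$ and the weights are $-r,\dots,r-1$, then $H^1_\Theta(E,\rho)$ contains the classes of all of Kudla's special cycles of codimension $r$. In particular it contains the class $\Theta_0$ of \cite{Dis} whenever that class is defined.
\end{theoA}

Nothing is lost by excluding exceptional places, since $\Theta_0$ vanishes when $\wp$ contains one \cite[\S2.3]{Dis}. Our second result shows that the construction gives nonzero Euler systems in every dimension.

\begin{theoA}\label{B}
Suppose that $F\neq\Q$ and $p>n\geq2$. Let $a_\tau\geq0$ be integers with $a_\tau+a_{\bar\tau}=n$. Suppose that $a_\tau$ is constant on the embeddings inducing some $p$-adic place $w$ of $E$ that is split over $F$. Then there are infinitely many irreducible $\rho$, no two of them twists of each other, which satisfy (1)--(3), have weights $h_{\tau,i}=a_\tau-i$, and have $H^1_\Theta(E,\rho)\neq0$.
\end{theoA}

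Disegni's weights are the case $a_\tau=r$. There the nonzero class can be taken to be that of a special cycle.

\begin{rema}
Suppose that $G_{E[1](\mu_{p^\infty})}$ contains two elements whose coinvariants on $\rho$ have dimensions $1$ and $0$. By Theorem \ref{A} with $\wp=\emptyset$ and the still unpublished theorem of Jetchev--Nekov\'a\v{r}--Skinner, as stated in \cite[\S1.4]{CFL},
\[H^1_\Theta(E,\rho)\neq0\quad\Longrightarrow\quad\dim H^1_f(E,\rho)=1.\]
The local obstructions to $H^1_\Theta(E,\rho)\neq0$ vanish exactly when $\varepsilon(\rho)=-1$ (Proposition \ref{real}). One would like a nonzero Euler system for \emph{every} such $\rho$, and we do not prove this. In minimal weight, a criterion in terms of $p$-adic $L$-functions is given in \cite{DL}.
\end{rema}

\begin{rema}
Raum \cite{Raum} has announced a proof of the modularity assumed in \cite{Dis}; we do not use it. Liu \cite{Liu26} defines special cycles for even $n$ and higher weights of which half are negative, and conjectures their modularity. Other JNS Euler systems in high rank concern symplectic or Rankin--Selberg representations \cite{GS,LS,CFL}. On modular curves, Burungale and Sangiovanni Vincentelli \cite{BS} obtain an Euler system from the product of a theta class and an Eisenstein class.
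\end{rema}

\subsection{Idea of the proof}
Theta series from $\mathrm U(1)$ give classes of degree one on unitary Shimura varieties \cite[Ch.~VIII]{BW}. The Galois group acts on them by a character, as Liu showed for constant coefficients \cite{Liu21}. We take the cup product of $n$ of them, as Kato does with two Siegel units \cite{Kato,Col}. Varying their CM types and coefficients, we reach all regular weights. At a split place the product depends on a Schwartz function on $n\times n$ matrices, and the Euler factors come from Godement--Jacquet theory, as in \cite{Dis}. Our $p$-adic test vectors are modelled on \cite{Dis,DL,Loe}.

The main difficulty is integrality. We restrict from a larger Shimura variety, on which we need only the translates of finitely many classes. This introduces an unwanted factor, which we control by strong approximation. Restriction from a larger variety, a device used in \cite{Kud}, also gives a substitute for modularity. For Theorem \ref{B}, we detect the cup product at a CM point. We then pass to supercuspidal forms by a congruence, following an idea of Scholze \cite{Sch,FS}.

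In \S\ref{sec2} we construct the system and reduce Theorem \ref{A} to two statements, which are proved in \S\ref{sec3}. In \S\ref{sec4} we prove Theorem \ref{B}. The endoscopic classification \cite{KMSW} is used only in \S\ref{sec4}.

\section{The Euler system of Theta classes}\label{sec2}

\subsection{Setup}\label{setup}

\subsubsection{Notation}
We write $\A$ for the ad\`eles of $F$, and $\varpi$, $q$ for a uniformiser and the size of the residue field at a finite place. Uniformisers correspond to geometric Frobenius elements, and we identify algebraic Hecke characters with Galois characters. The ring $\sO$ is the ring of integers of a large finite extension of $\Q_p$.

For an irreducible representation $\pi$ of $\GL_j$ over a local field, let $R(\pi)$ be the Langlands parameter of $\pi|\det|^{(1-j)/2}$. Let $\Pi$ be a conjugate self-dual, regular algebraic, cuspidal representation of $\GL_n(\A_E)$ of weight $\lambda$. Its Galois representation $r(\Pi)$ has Hodge--Tate weights $\lambda_{\tau,i}+n-i$. At every finite $w$, the component $\Pi_w$ is tempered and $\WD(r(\Pi)_w)^{\mathrm{F\text{-}ss}}=R(\Pi_w)$; see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}.

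Let $T=\mathrm U(1)$ and $\Gamma=T(F)\backslash T(\A^\infty)$. Through $z\mapsto z/\bar z$, the group $\Gamma$ is the Galois group of an abelian extension $E_\infty/E$. As in \cite{Dis}, $E[m]$ is the field fixed by $C(m)=T(\A^\infty)\cap(1+m\widehat{\sO}_E)$. We put $\Gamma_m=\mathrm{Gal}(E[m]/E)$.

\subsubsection{Shimura varieties}
Fix $\tau_0\colon E\to\bC$. Let $V$ be a hermitian space over $E$ of dimension $N\geq2$, of signature $(N-1,1)$ at $\tau_0$ and positive definite at the other infinite places. Put $H=\mathrm U(V)$. At a split place $v=w\bar w$ we identify $H(F_v)=\GL(V_w)$ and $T(F_v)=E_w^\times=F_v^\times$.

Let $X=(X_K)$ be the tower of Shimura varieties over $E$, of dimension $N-1$, and let $\bX=X_{\overline E}$. The determinant gives a bijection $\delta\colon\pi_0(\bX)\to\Gamma$. There are two conjugate Shimura data. We choose the one for which $G_E$ acts on $\chi(\delta)\in H^0(\bX)$ by $\chi$, for all finite order characters $\chi$ of $\Gamma$. The other is obtained by conjugating the action of $E$ on $V$. Levels are always taken sufficiently small above some auxiliary prime, so that they are neat.

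An algebraic representation $\xi$ of $\mathrm{Res}_{F/\Q}H$ defines a $p$-adic local system. We write $H^i(X,\xi)$ and $H^i(\bX,\xi)$ for the limits over $K$ of continuous \'etale cohomology. The first carries the Hochschild--Serre filtration $\Fil^\bullet$, and we write $z\mapsto\bar z$ for the map to the second. An element $h\in H(\A^\infty)$ takes a class of level $K$ that is integral for a lattice $\xi_\sO$ to a class of level $hKh^{-1}$ that is integral for $h_p\xi_\sO$.

Over a finite extension of $E$, the variety $X_K$ is a union of components of a PEL variety \cite[\S3]{RSZ}, and $\xi$ is cut out from Tate twists of the cohomology of abelian schemes. Hence $\xi$ is pure of weight $0$, and all the cohomology groups below, including relative ones, are de Rham at $p$ \cite{DN}. The Baily--Borel boundary is finite. So $IH^i$ equals $H^i$ for $i<N-1$ and $H^i_c$ for $i>N-1$, and $IH^{N-1}$ is the part of weight $N-1$ in $H^{N-1}$. The group $IH^i$ is pure of weight $i$, and $H^i$ has weights $\geq i$.

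At a split place of hyperspecial level, let $T_{w,i}$ be the Hecke operator of $\mathrm{diag}(\varpi1_i,1_{N-i})\in\GL(V_w)$, and put
\[Q_w(Y)=\sum_{i=0}^N(-1)^iq^{i(i-1)/2}\,T_{w,i}\,Y^{N-i}.\]
We use the \emph{congruence relation}: if $w$ lies above a prime $\ell\neq p$ that is unramified in $E$ and at which $K$ is hyperspecial, then $Q_w(\Fr_w)$ is nilpotent on $H^i(\bX_K,\xi)$ and $H^i_c(\bX_K,\xi)$. For constant torsion coefficients this is the relation of Blasius--Rogawski, proved for Shimura varieties of abelian type in \cite[\S1.4]{DHKZ}. The Hochschild--Serre sequences of the covers that trivialise $\xi_\sO/p^j$ give it for $\xi$, and duality gives it for $H_c^i$. Its normalisation is fixed by the action on $H^0$.

Hard Lefschetz for the Hodge bundle now gives the following.
\begin{quote}
(L)\quad Let $i<N-1$. For almost all split $w$, if $\alpha$ is an eigenvalue of $\Fr_w$ on a generalised eigenspace of the $T_{w,\bullet}$ in $H^i(\bX_K,\xi)$, then $\alpha$ has weight $i$, and $\alpha,q\alpha,\dots,q^{N-1-i}\alpha$ are roots of the corresponding specialisation of $Q_w$.
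\end{quote}

\subsubsection{Weil representations}
Fix a nontrivial character of $F\backslash\A$. Let $W$ be a skew-hermitian line, and let $\mu$ be a Hecke character of $E$ extending the quadratic character of $E/F$. They determine a Weil representation of $H(\A)$ \cite{HKS}, with finite part $\omega$ and with an $H(F)$-invariant theta functional $\vartheta$. For every nonzero archimedean vector $\varphi$, the functional $\vartheta(\varphi\ot\cdot)$ is nonzero: take a function concentrated near a rational point where $\varphi\neq0$.

The signs of $W$ at infinity define a CM type $\Phi$, normalised as follows. Suppose that
\begin{equation}\label{mu}
\mu_\infty(z)=\prod_{\tau\in\Phi}\tau z/|\tau z|.
\end{equation}
For $\tau\in\Phi$, let $z_1,\dots,z_N$ be orthogonal coordinates on $V_\tau=V\ot_{E,\tau}\bC$, the negative direction (if any) being the last. Then the Fock model at $\tau$, with its natural action of $\mathfrak{gl}(V_\tau)$, is $\bC[z]=\bC[z_1,\dots,z_N]$ at a definite place, and $\bC[z][z_N^{-1}]/\bC[z]$ at the indefinite place. Every CM type occurs, and $-W$ has type $\bar\Phi$.

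A \emph{datum} is a triple $(W,\mu,k)$ with $\mu$ as in \eqref{mu} and $k\in\Z_{\geq0}^\Phi$. We attach to it
\[\nu=\mu|\cdot|_E^{-1/2},\qquad\xi=\bigotimes_{\tau\in\Phi}\mathrm{Sym}^{k_\tau}V_\tau.\]
The character $\nu$ is algebraic of weight one. Its Hodge--Tate weights are $0$ on $\Phi$ and $1$ on $\bar\Phi$.

Given $d$ data, we put $W=\bigoplus W_i$, $\omega=\bigotimes\omega_i$, $\xi=\bigotimes\xi_i$, $\mu=\prod\mu_i$ and $\nu=\prod\nu_i$. After a choice of splitting character, $G=\mathrm U(W)$ acts as well. It commutes with $H$, and $G(F)$ fixes $\vartheta$. At a split place,
\begin{equation}\label{model}
\omega_v=\sS(V_w^d),\qquad(h\phi)(x)=\nu_w(\det h)\,\phi(h^{-1}x),
\end{equation}
and $G(F_v)=\GL_d(F_v)$ acts by right translation, up to a character. For each datum, the models at $w$ and $\bar w$ are related by a Fourier transform.

Let $\nu_w$ be unramified and let $\Lambda\subset V_w$ be a lattice. If the reduction of $x\in\Lambda^d$ has rank $e$, then $x$ lies in $\binom{N-e}{i}_q$ of the lattices that define $T_{w,i}$. By the $q$-binomial theorem,
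\begin{equation}\label{binom}
\big(Q_w(Y)\one_{\Lambda^d}\big)(x)=Y^e\prod_{j=0}^{N-e-1}\big(Y-\nu_w(\varpi)q^j\big),
\end{equation}
and the left side vanishes outside $\Lambda^d$.

\begin{lemm}\label{sep}
Let $N\geq2d$, and let finitely many vectors in $\omega^K$ be given. At almost every split place, there is a spherical Hecke operator that fixes them and kills $H^{d-1}(\bX_K,\xi)$.
\end{lemm}
\begin{proof}
By \eqref{binom}, the vectors are killed by the ideal generated by the $Q_w(\nu_w(\varpi)q^j)$ for $0\leq j<N-d$. Suppose that a character vanishing on this ideal occurs in $H^{d-1}$. Its Hecke polynomial has $N-d$ roots of weights $d,d+2,\dots$. By (L), it also has $N-d+1$ roots of weights $d-1,d+1,\dots$. This makes more than $N$ roots. So the ideal is coprime to the annihilator of $H^{d-1}$.
\end{proof}

We will often enlarge $V$ to $V'=V\oplus V_0$, with $V_0$ totally positive definite. Objects attached to $V'$ carry a prime, and $\omega'=\omega\ot\omega_0$. We write $i^*$ for pullback along $X\to X'$ followed by the projection $\xi'\to\xi$. We put $\vartheta_0=\vartheta(1\ot\cdot)$, a nonzero $\mathrm U(V_0)(F)$-invariant functional on $\omega_0$.

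\subsection{Classes of degree one and their products}
Take one datum. At the indefinite place, $Y\mapsto(Yz_N)/z_N$ is a cocycle of $\mathfrak{gl}(V_\tau)$ with values in the Fock model. It is nonzero and vanishes on $\mathfrak{gl}_{N-1}\times\mathfrak{gl}_1$, so it is a relative cocycle. Multiply it by the invariant $\xi$-valued polynomial $(z_\tau)_\tau\mapsto\bigotimes z_\tau^{k_\tau}$, where $z_\tau\in V_\tau$. Applying $\vartheta$ gives closed $\xi$-valued $1$-forms, and hence an equivariant map $\bar\theta\colon\omega\to H^1(\bX,\xi)$.

\begin{prop}\label{deg1}
The map $\bar\theta$ has a unique equivariant lift $\theta\colon\omega\to H^1(X,\xi\ot\nu^{-1})$. We have
\begin{equation}\label{res}
i^*\theta'(\phi\ot\phi_0)=\vartheta_0(\phi_0)\,\theta(\phi).
\end{equation}
If $\chi$ is a finite order character of $\Gamma$, then replacing $\mu$ by $\mu\chi$ replaces $\theta$ by $\theta\cup\chi(\delta)$.
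\end{prop}
\begin{proof}
The last two assertions hold for the differential forms, hence for $\bar\theta$. We claim that $G_E$ acts on $\bar\theta(\phi)$ by $\nu$. By restriction we may assume that $N\geq3$. Let $M\subset H^1(\bX_K,\xi)$ be the subspace killed by $Q_w(\nu_w(\varpi)q^j)$, for $0\leq j<N-1$ and almost all split $w$. It is Galois stable, and it contains $\bar\theta(\phi)$ by \eqref{binom}. By (L), an eigenvalue of $\Fr_w$ on $M$ other than $\nu_w(\varpi)$ would give $2N-2>N$ roots of a Hecke polynomial. So $M\ot\nu^{-1}$ is unipotent, by Chebotarev. It is also de Rham. A de Rham extension of $\Qpb$ by $\Qpb$ is everywhere unramified, hence split. Therefore $M\ot\nu^{-1}$ is trivial.

The obstruction to lifting $\bar\theta(\phi)$ lies in $H^2(E,H^0)$, and the ambiguity lies in $H^1(E,H^0)$. An operator $\st$ from Lemma \ref{sep} fixes $\phi$ and kills both groups. So exactly one lift is fixed by $\st$. It is independent of $\st$ because these operators commute, and so it is linear and equivariant in $\phi$. Every equivariant lift is fixed by $\st$, which gives uniqueness. The remaining assertions follow from uniqueness.
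\end{proof}

For $d$ data, define
\[\Theta\colon\omega\to H^d(X,\xi\ot\nu^{-1}),\qquad\Theta(\phi_1\ot\dots\ot\phi_d)=\theta_1(\phi_1)\cup\dots\cup\theta_d(\phi_d).\]
This map is $H(\A^\infty)$-equivariant and satisfies \eqref{res}. The next result replaces modularity.

\begin{prop}\label{mod}
The following hold modulo $\Fil^2$.
\begin{enumerate}
\item Let $\Sigma$ be a finite set of finite places, $\phi\in\omega$, and $g\in G(\A^\infty)$. Then $\Theta(g\phi)$ lies in the span of the $\Theta(g'\phi)$ with $g'\in G(\A^{\infty,\Sigma})$.
\item Suppose that $d=2r<2N$, that all $k_i=0$, and that $(W_{r+i},\mu_{r+i})=(-W_i,\mu_i^{-1})$, so that $\nu^{-1}=\Qpb(r)$. Then the image of $\Theta$ is the span of the classes of Kudla's special cycles of codimension $r$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\dim V'\geq2d$. By Lemma \ref{sep}, a linear relation among values of equivariant maps $\omega'\to H^d(X',\xi'\ot\nu^{-1})$ holds modulo $\Fil^2$ as soon as it holds on $\bX'$.

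The class $\bar\Theta'(\phi')$ is obtained by applying $\vartheta$ to the wedge product of the $d$ cocycles. Acting first by $g\in G(\A)$, we get a continuous function $\bar\Theta'(g,\phi')$ on $G(F)\backslash G(\A)$, with values in a finite-dimensional space. By weak approximation, $G(F)G(\A^{\infty,\Sigma})$ is dense in $G(\A)$. So all its values lie in the span of its values on $G(\A^{\infty,\Sigma})$.

For (1), take $\phi'=\phi\ot\phi_0$ with $\vartheta_0(g\phi_0)=1$, and restrict the resulting relation to $X$ using \eqref{res}.

In (2), the wedge product is the Kudla--Millson form, written in the Fock model, up to a nonzero scalar \cite{KM,BMM}. By \cite{KM}, the Fourier coefficients of $\bar\Theta'(g,\phi')$ are the geometric classes of the weighted special cycles, multiplied by nonzero functions of $g_\infty$. So those classes span the image of $\bar\Theta'$. Each weighted special cycle is equivariant in $\phi'$, and therefore (2) holds on $X'$. By the pullback formula \cite[\S3A]{Liu11}, the generating series for $\phi\ot\phi_0$ restricts to the series for $\phi$ times the theta series of $\phi_0$. If $\phi_0$ is the characteristic function of a small lattice, only the constant term of that theta series contributes to a given coefficient. So restriction maps the span of the special cycles on $X'$ onto that on $X$. It also maps the image of $\Theta'$ onto that of $\Theta$.
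\end{proof}

\subsection{Theta classes}
Fix a CM type $\Phi_0$ which, above each split $p$-adic place of $F$, consists of all the embeddings inducing one place of $E$. Given $\rho$ and $\tau\in\Phi_0$, put
\[a_\tau=\#\{i:h_{\tau,i}\geq0\},\qquad\lambda_{\tau,i}=h_{\tau,i}-a_\tau+i.\]
The $\lambda_{\tau,i}$ are non-increasing in $i$. They are $\geq0$ for $i\leq a_\tau$, and $\leq0$ for $i>a_\tau$. We take $\dim V=n$, and $n$ data such that
\[\tau\in\Phi_i,\ \ k_{i,\tau}=\lambda_{\tau,i}\quad(i\leq a_\tau);\qquad\bar\tau\in\Phi_i,\ \ k_{i,\bar\tau}=-\lambda_{\tau,i}\quad(i>a_\tau).\]
Then $\rho\ot\nu=r(\Pi)$ with $\Pi$ conjugate self-dual of weight $\lambda$. By Pieri's rule and the Cartan product, $\xi$ contains the irreducible representation $\xi_\lambda$ of highest weight $\lambda$.

A \emph{realisation} of $\rho$ is an $H(\A^\infty)\times G_E$-equivariant map
\[\beta\colon H^{n-1}(\bX,\xi\ot\nu^{-1})\to\sigma\ot\rho,\]
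where $\sigma$ is irreducible and admissible, and $\sigma_v\cong\Pi_w$ at all split places. Nonzero realisations exist, by Proposition \ref{real}.

The roots of $Q_w$ on $\sigma$ have weight $n-1$, while $H^n(\bX_K,\xi)$ has weights $\geq n$. So at almost every split place, the congruence relation gives a spherical operator $\st$ that acts by $1$ on $\sigma$ and by $0$ on $H^n(\bX_K,\xi)$. This holds for any algebraic coefficient system. For a finite-dimensional Galois module $R$, put
\[\beta_*\colon H^n(X,\xi\ot\nu^{-1}\ot R)\to\sigma\ot H^1(E,\rho\ot R),\qquad\beta_*z=\beta(\st z\bmod\Fil^2).\]
This is independent of $\st$, is equivariant, and kills $\Fil^2$.

\begin{defi}\label{def}
The space $H^1_\Theta(E,\rho)$ is spanned by the classes $f\beta_*\Theta(\phi)$, for all $V$, data and $\beta$ as above, all $\phi\in\omega$, and all linear forms $f$ on $\sigma$.
\end{defi}

\begin{prop}\label{sel}
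We have $H^1_\Theta(E,\rho)\subset H^1_f(E,\rho)$.
\end{prop}
\begin{proof}
Each $\WD(\rho_w)$ is pure of weight $-1$. So $H^1(E_w,\rho)=0$ for $w\nmid p$, and $H^1_f=H^1_g$ for $w\mid p$. It remains to show that Theta classes are de Rham.

Let $\dim V'=n+1$, and use the coefficients $\xi'\ot\nu^{-1}$ on both $X$ and $X'$. We claim that $\rho$ is not a subquotient of $H^{n-1}(\bX')$. By Sen's theorem and Chebotarev, $\rho(\Fr_w)$ has $n$ distinct eigenvalues for infinitely many split $w$. Being irreducible, $\rho$ would occur in a single generalised Hecke eigenspace at $w$. Then (L) would give $2n>n+1$ roots of a Hecke polynomial. This proves the claim.

Let $z=\Theta'(\phi\ot\phi_0)$ with $\vartheta_0(\phi_0)=1$. Replacing $\phi$ by $\st\phi$, we may assume that $\bar z$ restricts to zero on $\bX$. Consider, at finite level, the exact sequence
\[H^{n-1}(\bX')\to H^{n-1}(\bX)\to H^n(\bX',\bX)\to H^n(\bX')\to H^n(\bX).\]
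By the claim, $f\beta$ kills the image of the first arrow. Pulling back along $\bar z$ and pushing out along $f\beta$, we obtain an extension of $\Qpb$ by $\rho$. Its class is $\pm f\beta_*\Theta(\phi)$ by \cite[Lemma 9.5]{Jan}. It is de Rham because $H^n(\bX',\bX)$ is.
\end{proof}

\subsection{Two auxiliary statements}
The next two propositions are proved in \S\ref{sec3}.

\subsubsection{Integrality}
Take one datum and a possibly infinite set $P$ of split places. For each $v\in P$ choose $w\mid v$. If $v\mid p$, we require that all embeddings inducing $w$ lie in $\Phi$. Then every $\nu_w$ takes values in $\sO^\times$. Let $V_P$ be the restricted product of the $V_w$, so that $\omega=\omega^P\ot\sS(V_P)$, and let $\sO_P=\prod_{v\in P}\sO_{F_v}$. A lattice $\Lambda\subset V_P$ defines a lattice $\xi(\Lambda)=\bigotimes\mathrm{Sym}^{k_\tau}\Lambda_\tau$ in $\xi$, where we use fixed lattices at the $p$-adic places outside $P$.

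Let $\mathfrak c\subset\sO_P$ be an open ideal. The group $A=\sO_P^\times\cap(1+\mathfrak c)$ acts on $\sS(V_P)$ by scaling the variable. A distribution $\kappa$ on $A$ then acts on $\omega$ and commutes with $H(\A^\infty)$.

\begin{prop}\label{int}
Fix $\phi^P\in\omega^P$, a level $K^P$ fixing it, and a lattice $\Lambda^\circ\subset V_P$. There exist a $\Qpb$-valued distribution $\kappa$ on $A$ of total mass $1$, and an integer $e$, with the following property. For every coset $x+\Lambda\subset\Lambda^\circ$ of a lattice, and every open $J\subset\GL(\Lambda^\circ)$ fixing the vector $\one_{x+\Lambda}$, the class
\[p^e\,\theta(\phi^P\ot\kappa\one_{x+\Lambda})\]
lies in the image of $H^1(X_{K^PJ},\xi(\Lambda^\circ)\ot\nu^{-1})$.
\end{prop}

\subsubsection{Test vectors at $p$}\label{testp}
Return to the $n$ data attached to $\rho$. Let $v\in\wp$, and let $w\mid v$ be the place whose embeddings lie in $\Phi_0$. For these embeddings, $a_\tau$ equals $a=\dim\rho_w^-$. Put $b=n-a$. We use the model at $w$ for the first $a$ data, and the model at $\bar w$ for the others. Then $\omega_v$ consists of the Schwartz functions of
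\[x=\binom{x_1}{x_2}\in M_{n,a}(F_v),\qquad y=(y_1\ \,y_2)\in M_{b,n}(F_v),\]
with $x_1$ and $y_2$ square. The group $\GL_n(F_v)$ acts through $(x,y)\mapsto(hx,yh^{-1})$, up to a character. We scale the rows of $y$ so that one passes to \eqref{model} by the Fourier transform in $y$ for an additive character $\psi$ of conductor $\sO_{F_v}$.

Let $L=\GL_a\times\GL_b$, and let $U^+$ and $U^-$ be the upper and lower unipotent radicals. A subscript $c$ denotes the principal congruence subgroup of level $\varpi^c$. We take $c\geq1$ so large that all the $\nu_i$ are trivial on $1+\varpi^c\sO_{F_v}$ at $w$ and $\bar w$. Put
\[J_c=U_c^-L_cU_c^+,\qquad t_v=\mathrm{diag}(1_a,\varpi1_b),\qquad\lambda_v=\prod_{\tau\mid w}\prod_{i>a}\tau(\varpi)^{\lambda_{\tau,i}}.\]
For $s\geq0$, let $\phi_{v,s}$ be the characteristic function of the set
\[x_1\equiv1,\ y_2\equiv1\pmod{\varpi^{c+s}},\qquad x_2\equiv0,\ y_1\equiv0\pmod{\varpi^c}.\]

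\begin{prop}\label{ord}
For all large $c$ there is a linear form $f_v$ on $\sigma_v$, invariant under $U^-L_c$, such that $q^{ab}f_v\circ t_v=\alpha_vf_v$ with $\alpha_v/\lambda_v\in\sO^\times$. If $v$ is not exceptional, then $f_v(Z\phi_{v,0})\neq0$ for some equivariant map $Z\colon\omega_v\to\sigma_v$.
\end{prop}

\subsection{The Euler system}
Fix $\beta$, a tensor $\phi^\wp=\bigotimes_i\phi_i^\wp\in\omega^\wp$, and $f^\wp\in(\sigma^\wp)^\vee$. Put $f=f^\wp\ot\bigotimes_{v\in\wp}f_v$. Let $\sM_1'\subset\sM_1$ be a cofinite set of places at which the $\nu_i$ are unramified and $\phi^\wp$ has the factor $\one_{M_n(\sO_{F_v})}$, in the model \eqref{model}. Let $P=\sM_1'\cup\wp$, and let $\phi^P$ be the remaining factor. Apply Proposition \ref{int} to each datum, with the standard lattices and with $\mathfrak c=\prod_{v\in\wp}v^c$. Let $\kappa$ be the tensor product of the $n$ resulting operators, and let $\xi_\sO$ be the tensor product of the $n$ lattices.

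Let $R_m=\sO[\Gamma_m]$, with $g\in G_E$ acting by $[g]^{-1}$. Then $\delta$ defines a class $\delta_m\in H^0(X_J,R_m)$ whenever $\det J\subset C(m)$. Shapiro's lemma gives $H^1(E,\rho\ot R_m)=H^1(E[m],\rho)$. Under it, multiplication by $\Gamma_m$ is the Galois action, and $R_{mv}\to R_m$ induces the trace. For $\Psi\in\omega\ot R_m$, put
\[\Theta_m(\Psi)=\Theta(\kappa\Psi)\cup\delta_m,\qquad h\star\Psi=[\det h]\cdot h\Psi.\]
Then $\Theta_m(h\star\Psi)=h\,\Theta_m(\Psi)$.

For $m$ supported in $P$, define $\Psi_m=\phi^P\ot\bigotimes_{v\in P}\Psi_v$ by
\[\Psi_v=\begin{cases}\one_{M_n(\sO_{F_v})}&\text{if }v\in\sM_1',\ v\nmid m,\\
g\mapsto\one_{\GL_n(\sO_{F_v})}(g)\,[\det g]&\text{if }v\in\sM_1',\ v\mid m,\\
(x,y)\mapsto\phi_{v,0}(x,y)\,[\det x_1/\det y_2]&\text{if }v\in\wp.\end{cases}\]
Set $c_m=f\beta_*\Theta_m(\Psi_m)$ and $c_0=\Tr_{E[1]/E}c_1$.

\begin{rema}
The tame test function in \cite[\S3.2]{Dis} is $\one_{\GL_n(\sO_{F_v})}$, without the factor $[\det g]$. We need the factor, because a spherical test vector contributes zero at every character ramified at $v$. For this reason we compare only the base classes of the two constructions.
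\end{rema}

\begin{theo}\label{ES}
The classes $c_m$ extend to a JNS Euler system, and
\[c_0=f\beta_*\Theta\Big(\phi^\wp\ot\bigotimes_{v\in\wp}\phi_{v,0}\Big).\]
\end{theo}
\begin{proof}
The formula for $c_0$ holds because $\kappa$ fixes $A^n$-invariant vectors. By Proposition \ref{deg1}, the image of $c_m$ under a character $\chi$ of $\Gamma_m$ is a Theta class for $\rho\ot\chi^{-1}$. So $c_m$ is a Selmer class by Proposition \ref{sel}.

\emph{Norm relations.} If $v\in\wp$, then $\Psi_{mv}$ maps to $\Psi_m$, which gives \eqref{NR}. If $v\in\sM_1'$ and $v\nmid m$, then the image of $\Psi_{mv}$ in $\omega\ot R_m$ has the factor $\one_{\GL_n(\sO_{F_v})}$ at $v$. By \eqref{binom}, this image equals $Y^{-n}Q_w(Y)\star\Psi_m$ for $Y=\nu_w(\varpi)[\Fr_w]$. On spherical vectors of $\sigma_v$, the polynomial $Q_w$ is the characteristic polynomial of $\Fr_w$ on $\rho\ot\nu$. Hence
\[\Tr_{E[mv]/E[m]}c_{mv}=\det\big(1-[\Fr_w]^{-1}\rho(\Fr_w)\big)\,c_m.\]
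This is \eqref{NR}, since $\rho^*(1)\cong\rho^{\mathrm c}$ and $[\Fr_{\bar w}]=[\Fr_w]^{-1}$.

\emph{Integrality.} Let $K=K^P\prod_{v\in\sM_1'}\GL_n(\sO_{F_v})\prod_{v\in\wp}J_c$. Choose $s$ with $c+s\geq v(m)$ for all $v\in\wp$. Define a vector $\phi$ and a subgroup $J$ by changing the components of $\Psi_m$ and $K$ as follows:
\begin{itemize}
\item at $v\in\sM_1'$ dividing $m$, take $J_v=1+\varpi M_n(\sO_{F_v})$ and $\phi_v=\one_{J_v}$;
\item at $v\in\wp$, take $J_v=U_c^-L_{c+s}U^+_{c+s}$ and $\phi_v=\phi_{v,s}$.
\end{itemize}
Then $\phi$ is a tensor product of $n$ vectors as in Proposition \ref{int}, each fixed by $J$, and $\det J\subset C(m)$. So $p^e\Theta_m(\phi)$ is integral of level $J$ for $\xi_\sO\ot R_m$, with $e$ independent of $m$ and $s$.

Write $t$, $\alpha$, $\lambda_\wp$ and $U^-$ for the products over $v\in\wp$. The element $t_v$ preserves the lattice of columns, and sends the lattice of rows into $\varpi^{-1}$ times itself. Hence $t\xi_\sO\subset\lambda_\wp\xi_\sO$. Moreover $t_v^sJ_vt_v^{-s}=U^-_{c+s}L_{c+s}U^+_c\subset J_c$. Pushing forward to level $K$, we find that
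\[z_m=p^e\lambda_\wp^{-s}\sum_{k\in K/t^sJt^{-s}}kt^s\,\Theta_m(\phi)\]
is integral of level $K$. Summing $k\star\phi_v$ over $\GL_n(\sO_{F_v})/J_v$ at a tame place, or over $L_c/L_{c+s}$ at a place in $\wp$, gives $\Psi_v$. Therefore
\[z_m=p^e\lambda_\wp^{-s}\sum_{u\in U_c^-/U^-_{c+s}}ut^s\,\Theta_m(\Psi_m),\qquad f\beta_*z_m=p^e(\alpha/\lambda_\wp)^s\,c_m,\]
and $\alpha/\lambda_\wp$ is a unit. A fixed integral multiple of the operator $\st$ defining $\beta_*$ kills the finitely generated module $H^n(\bX_K,\xi_\sO)$. The map $f\beta$ sends $H^{n-1}(\bX_K,\xi_\sO\ot\nu^{-1})$ into a fixed lattice of $\rho$. So all the $c_m$ come from one lattice.

\emph{The remaining places.} Write a general $m$ as $m'm''$, where $m''$ is the part supported in the finite set $\sM_1\setminus\sM_1'$. Put
\[c_m=[E[m]:E[m']]^{-1}\ \mathrm{res}\Big(\prod_{v\mid m''}P_{\bar w}(\Fr_{\bar w})\,c_{m'}\Big).\]
The degrees are bounded, and \eqref{NR} is immediate on each character of $\Gamma_m$.
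\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The base classes of JNS Euler systems form a vector space $\mathscr B$. Let $f_v^\circ\in\sigma_v^\vee$ be the average of $f_v$ over $J_c$. Since $J_c$ fixes $\phi_{v,0}$, we may replace $f_v$ by $f_v^\circ$ in the formula for $c_0$. The map $\phi\ot f\mapsto f\beta_*\Theta(\phi)$ factors through
\[\Big(\bigotimes_{v\in\wp}\pi_v\Big)\ot\omega^\wp\ot(\sigma^\wp)^\vee,\qquad\pi_v=(\omega_v\ot\sigma_v^\vee)_{H(F_v)}.\]
Let $\varsigma\in\bigotimes\pi_v$ be the image of $\bigotimes(\phi_{v,0}\ot f_v^\circ)$. It is nonzero by Proposition \ref{ord}. By Theorem \ref{ES}, the space $\varsigma\ot\omega^\wp\ot(\sigma^\wp)^\vee$ maps into $\mathscr B$. By Proposition \ref{mod}(1), the same holds for all translates of $\varsigma$ under $\prod_{v\in\wp}G(F_v)$. These translates span $\bigotimes\pi_v$, because the full theta lift to $\GL_n$ of a generic irreducible representation of $\GL_n$ is irreducible \cite{FSX}. Hence $H^1_\Theta(E,\rho)\subset\mathscr B$.

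In minimal weight we can choose the data as in Proposition \ref{mod}(2), so special cycles give Theta classes. The class $\Theta_0$ is obtained by applying a linear form to their modular generating series. It is therefore a linear combination of the Fourier coefficients of that series.
\end{proof}

\section{Integrality and local study}\label{sec3}

\subsection{Proof of Proposition \ref{int}}

\subsubsection{An auxiliary definite space}
Let $V_1$ be a totally positive line. Choose a vector $\phi_1$ in its Weil representation with $\vartheta_0(\phi_1)\neq0$, fixed by an open subgroup $A'\subset A$. For $V_0=V_1^{\oplus2j}$, the vector $\sum_{a\in A/A'}(a\phi_1)^{\ot2j}$ is $A$-invariant, and $\vartheta_0$ takes the value $\sum_a\vartheta_0(a\phi_1)^{2j}$ on it. This power sum is nonzero for some $j\geq1$, which we fix. Thus $\vartheta_0$ is nonzero on $\omega_0^A$.

Put $S=\SU(V_0)$. Choose an inert place $u\nmid p$ at which $V_0$ is split, and an open compact subgroup $U_0\subset S(F_u)$ of pro-order prime to $p$. We claim that $U_0$ does not fix the restriction of $\vartheta_0$ to $\omega_0^A$. Otherwise, the stabiliser of this functional in $S(F_u)$ is open and is normalised by the dense subgroup $S(F)$. It is then normal, and so contains the unipotent radicals of two opposite Siegel parabolics. In the Schr\"odinger model $\sS(E_u^j)$, the functionals fixed by one radical are the multiples of evaluation at $0$. Those fixed by the other are the multiples of the integral. This is a contradiction.

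We can therefore find $\phi_0^P\in\omega_0^P$ with zero average over $U_0$, and an $A$-invariant $\Z$-valued function $\phi_{0,P}$, such that $\vartheta_0(\phi_0^P\ot\phi_{0,P})=1$. Put
\[M=\Z_p[U_0]\phi_0^P,\qquad\sL=M\ot_{\Z_p}\sS(V_{0,P},\Z_p)\subset\omega_0.\]
The module $M$ is finitely generated, and averaging over $U_0$ kills $\sL$. Moreover $\sL$ is stable under an open subgroup $\mathscr U\subset S(\A^\infty)$ that contains $U_0$ and all $S(F_v)$ for $v\in P$.

\subsubsection{The distribution}
Choose a cofinal chain $A=A_0\supset A_1\supset\cdots$ of open product subgroups, in which consecutive terms differ at one place. Let $I_j$ be the image of
\[\sL^{A_j}\to\Qpb[A/A_j],\qquad\phi_0\mapsto\sum_{a\in A/A_j}\vartheta_0(a\phi_0)[a].\]
The projection of group rings maps $I_{j+1}$ to $I_j$, and corresponds to the trace $\sL^{A_{j+1}}\to\sL^{A_j}$.

We claim that $I_{j+1}\to I_j$ is surjective. Let $\epsilon$ be the map from $\sL^{A_j}$ onto the cokernel, and let $v$ be the place at which the two groups differ. Units act freely on $V_{0,w}\setminus\{0\}$, so every function that vanishes where $x_v=0$ is a trace. This applies to $h\phi_0-\phi_0$ for $h\in S(F_v)$. Thus $\epsilon$ is invariant under $S(F_v)$. It is also invariant under $S(F)\cap\mathscr U$, because $\vartheta_0$ is. By strong approximation, it is invariant under $\mathscr U$. Averaging over $U_0$ gives $\epsilon=0$.

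Since $1\in I_0$, successive lifts produce $\kappa\in\varprojlim I_j$ of total mass $1$.

\subsubsection{Boundedness}
Consider the cosets $y+\Lambda'\subset V'_P$ of lattices, with $\mathfrak cy\subset\Lambda'$. They form finitely many orbits under $\GL(V'_P)$. Since $M$ is finitely generated and the $\nu_w$ take unit values, equivariance gives one integer $e$ such that all the classes
\begin{equation}\label{basic}
p^e\,\theta'(\phi^P\ot\phi''\ot\one_{y+\Lambda'}),\qquad\phi''\in M,
\end{equation}
are integral for $\xi'(\Lambda')$. Their level is the product of a fixed group containing $K^P$ and the stabiliser of the vector $\one_{y+\Lambda'}$.

Given $x+\Lambda$, choose $A_j$ preserving it, and $\phi_0\in\sL^{A_j}$ representing the image of $\kappa$ in $I_j$. By \eqref{res},
\[\theta(\phi^P\ot\kappa\one_{x+\Lambda})=i^*\theta'(\phi^P\ot\Psi),\qquad\Psi=\sum_{a\in A/A_j}a\one_{x+\Lambda}\ot a\phi_0.\]
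Here $\Psi$ is an $A$-invariant $M$-valued function on a finite module
\[B=\big((\sO_Px+\Lambda)\oplus\Lambda_1\big)/(\Lambda\oplus\Lambda_0),\]
for some lattices $\Lambda_0\subset\Lambda_1$ in $V_{0,P}$. The component at $v$ of an $A$-orbit in $B$ is $y+\mathfrak cy$ if $v\mid\mathfrak c$, and $\sO_{F_v}y\setminus\varpi\sO_{F_v}y$ otherwise. So $\Psi$ is a sum of terms $\phi''\ot\one_{y+\Lambda'}$ as in \eqref{basic}, in which $y+\Lambda'$ is the preimage of a subset of $B$.

The group $J$ acts trivially on $B$, so it fixes each term. Each $\Lambda'$ projects into $\Lambda^\circ$, so $\xi'(\Lambda')$ projects into $\xi(\Lambda^\circ)$. Applying $i^*$ to the classes \eqref{basic} completes the proof.\qed

\subsection{Test vectors at places above $p$}
We keep the notation of \S\ref{testp}. The first lemma needs only that $a_\tau=a$ for all $\tau\mid w$. Its proof adapts the calculation in \cite[\S3.3]{Dis}.

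\begin{lemm}\label{GJ}
Let $\pi$ be an irreducible tempered representation of $\GL_n(F_v)$, and let $\pi'=\pi\ot\nu_w^{-1}$. Let $j\colon\pi'\to\pi_1\boxtimes\pi_2$ be an $L$-equivariant, $U^-$-invariant map onto an irreducible representation. Let $l\neq0$ be an $L_c$-invariant linear form on the target, and put $f=l\circ j$. If $\gamma(s,R(\pi_2|\det|^{-a}))$ has no pole at $s=0$, then $f(Z\phi_{v,0})\neq0$ for some equivariant $Z\colon\omega_v\to\pi$.
\end{lemm}
\begin{proof}
Choose $e\in\pi'$ with $f(e)\neq0$. After applying a power of $t_v$, we may assume that $e$ is fixed by the group $U^+_{-c}$ of elements of $U^+$ with entries in $\varpi^{-c}\sO_{F_v}$. Write $\phi'\in\sS(M_n(F_v))$ for the partial Fourier transform of $\phi$, and put
\[Z\phi=\int_{\GL_n(F_v)}\phi'(g)\,\pi'(g)e\,dg.\]
Since $|\nu_w|=|\cdot|^{-n/2}$, this is a Godement--Jacquet integral of a tempered representation at $1/2$. It converges absolutely \cite{Jac}, and $Z$ is equivariant by \eqref{model}.

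Let $\eta$ be the characteristic function of $1+\varpi^cM_b(\sO_{F_v})$. Its Fourier transform $\hat\eta$ is supported in $\varpi^{-c}M_b(\sO_{F_v})$ and is periodic under $M_b(\sO_{F_v})$. Write
\[g=\begin{pmatrix}1&0\\u_-&1\end{pmatrix}\begin{pmatrix}g_1&0\\0&g_2\end{pmatrix}\begin{pmatrix}1&u_+\\0&1\end{pmatrix}=\begin{pmatrix}g_1&g_1u_+\\u_-g_1&u_-g_1u_++g_2\end{pmatrix}.\]
Then $\phi'_{v,0}(g)$ vanishes unless $g_1\equiv1$ and $u_-\equiv0$ modulo $\varpi^c$, and $\varpi^cu_+$ is integral. On that set, it is a positive constant times $\hat\eta(g_2)$, and the Haar measure is proportional to $|\det g_2|^{-a}du_-\,dg_1\,dg_2\,du_+$.

Let $f^\circ$ be the average of $f$ over $J_c$. It agrees with $f$ on vectors fixed by $U_c^+$. These include $Z\phi_{v,0}$, and also $\mathrm{diag}(1,g_2)e$ whenever $\hat\eta(g_2)\neq0$. So $f(Z\phi_{v,0})$ is a positive multiple of
\[\int_{\GL_b(F_v)}\hat\eta(g_2)\,l\big(\pi_2(g_2)je\big)\,|\det g_2|^{-a}\,dg_2.\]
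By the functional equation \cite{Jac}, this is a nonzero multiple of $\gamma(0,R(\pi_2|\det|^{-a}))^{-1}f(e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ord}]
Let $\pi'=\sigma_v\ot\nu_w^{-1}$, so that $R(\pi')=\WD(\rho_w)^{\mathrm{F\text{-}ss}}$. By weak admissibility, the Frobenius slopes of $\WD(\rho_w^+)$ are negative, and those of $\WD(\rho_w^-)$ are non-negative. The generic representation $\pi'$ is induced from essentially square-integrable representations attached to segments. Along a segment, the slope decreases as the exponent of $|\det|$ increases. The Jacquet module for $U^-$ puts the higher exponents in the second block \cite[\S9]{Zel}.

Cut each segment where its slope becomes negative. By the geometric lemma, the unnormalised Jacquet module $\pi'_{U^-}$ has an irreducible subquotient $\pi_1\boxtimes\pi_2$ with
\[R(\pi_2|\det|^{-a})^{\mathrm{ss}}=\WD(\rho_w^+)^{\mathrm{ss}}.\]
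A module of finite length decomposes according to cuspidal support, so there is also a quotient with this property. Take $f_v=l\circ j$ as in Lemma \ref{GJ}. Since $\gamma$-factors depend only on the semisimplification, that lemma gives the last assertion.

Let $z$ be the scalar by which $\varpi1_b$ acts on $\pi_2$. Then $\alpha_v=q^{ab}\nu_w(\varpi)^bz$. Write $\sim$ for equality up to a unit. The Hodge--Tate weights of $\nu_w$ and of $\det\rho_w^+$ give
\[\nu_w(\varpi)\sim q^b,\qquad q^{ab+b(b-1)/2}z\sim\prod_{\tau\mid w}\prod_{i>a}\tau(\varpi)^{h_{\tau,i}}\sim\lambda_v\,q^{-b(b+1)/2}.\]
Hence $\alpha_v\sim\lambda_v$.
\end{proof}

The next lemma is needed for Theorem \ref{B}. Let $\Omega$ be the set of $(x,y)$ such that $x$ and $y$ have full rank and, if $ab\neq0$, also $yx\neq0$.

\begin{lemm}\label{Omega}
\leavevmode
\begin{enumerate}
\item If $\pi$ is a unitary principal series, some equivariant map $\omega_v\to\pi$ is nonzero on $\sS(\Omega)$.
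\item Every point of $\Omega$ has a neighbourhood $D$ for which there is a lattice $\Lambda\subset V_w$ with the following property. For each $z\in D$ there is $\zeta_z\in\End(\Lambda)$, whose characteristic polynomial is irreducible modulo $\varpi$, such that $\tr(\zeta_z(h-1))=0$ for all $h$ fixing $z$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Lemma \ref{GJ} applies to any irreducible quotient of the Jacquet module, since the $\gamma$-factor is then a product of central $\gamma$-factors of unitary characters. So $\phi_{v,0}\ot f^\circ$ is nonzero in $(\omega_v\ot\pi^\vee)_{H(F_v)}$. This suffices if $ab=0$.

Otherwise, a unipotent radical of $G(F_v)$ acts on $\omega_v$ by multiplication by the functions $\psi(\tr(yxu))$, for $u\in M_{a,b}(F_v)$. The coinvariants are irreducible and infinite-dimensional \cite{FSX}, so this radical fixes no nonzero vector in them. Hence some $(\psi(\tr(yxu))-1)\phi_{v,0}\ot f^\circ$ has nonzero image. The first factor is supported in $\Omega$.

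(2) If $ab=0$, stabilisers are trivial. Otherwise, $\ker y$ and $\operatorname{im}x$ have dimension $a$, and their sum has dimension $a+j$ with $1\leq j\leq\min(a,b)$. The integer $j$ determines this pair of subspaces up to $\GL(V_w)$. Let $\zeta_0$ be a root of unity of order $q^n-1$. We may identify $V_w$ with $F_v(\zeta_0)$ in such a way that $\ker y=\langle1,\dots,\zeta_0^{a-1}\rangle$ and $\operatorname{im}x=\zeta_0^j\ker y$. Take $\Lambda=\sO_{F_v}[\zeta_0]$. The order of $\zeta_0^j$ exceeds $q^{n/2}-1$, so it generates the residue field extension.

For $z=(x,y)$ near the given point, we can choose $\zeta_z\equiv\zeta_0^j$ modulo $\varpi$ that still maps $\ker y$ into $\operatorname{im}x$. If $h$ fixes $z$, then $h-1$ kills $\operatorname{im}x$ and has image in $\ker y$. Thus $\zeta_z(h-1)$ has square zero.
\end{proof}

\section{Non-vanishing}\label{sec4}

\subsection{Realisations and the root number}
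The use of the congruence relation in part (1) below follows the method of \cite{Nek}.

\begin{prop}\label{real}
Let $\sigma$ be an irreducible admissible representation of $H(\A^\infty)$ whose local base changes are the components of $\Pi$.
\begin{enumerate}
\item The $\sigma$-isotypic part of $H^{n-1}(\bX,\xi_\lambda)$ is a direct summand, isomorphic to $\sigma\ot r(\Pi)$.
\item The lines $W_i$ can be chosen so that $\mathrm{Hom}_{H(\A^\infty)}(\omega,\sigma)\neq0$ if and only if $\varepsilon(\rho)=-1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By the congruence relation and weights, the generalised Hecke eigenspace of $\Pi$ lies in $IH^{n-1}$. This group is $L^2$-cohomology, and is computed by the discrete spectrum. By \cite[Theorem 1.7.1]{KMSW}, $\sigma$ occurs there once with each of the $n$ discrete series of the relevant infinitesimal character, and with nothing else. So the isotypic part is a summand $\sigma\ot M$, where $M$ has dimension $n$ and has distinct Hodge--Tate weights at $\tau_0$.

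Put $r=r(\Pi)$. Let $\mathcal G$ be the Zariski closure of the image of $G_E$ on $M^{\mathrm{ss}}\oplus r$, and let $S$ be a maximal torus of $\mathcal G$. By the congruence relation and Chebotarev, every eigenvalue of $g\in\mathcal G$ on $M^{\mathrm{ss}}$ is an eigenvalue on $r$. By Sen's theorem, the weights of $S$ on $M^{\mathrm{ss}}$ are distinct. So $M^{\mathrm{ss}}$ and $r$ agree on $\mathcal G^\circ$. By Clifford theory, $r=\mathrm{Ind}_{\mathcal G_1}^{\mathcal G}r_1$ and $M^{\mathrm{ss}}=\mathrm{Ind}_{\mathcal G_1}^{\mathcal G}(r_1\ot\chi)$, where $r_1$ is irreducible on $\mathcal G^\circ$ and $\chi$ is a character of $\mathcal G_1/\mathcal G^\circ$.

Each component of $\mathcal G_1$ contains an element $g$ that normalises $S$ and a Borel subgroup containing it. This element acts on the highest weight line of $r_1$, of weight $\eta$ say, by a scalar $c$. Then $\chi(g)c\,\eta(s)$ is an eigenvalue of $r(gs)$ for all $s\in S$. As $S$ is irreducible, this eigenvalue occurs for all $s$ on the span of a single $g$-orbit of weight spaces, and $\eta$ is the average of that orbit. But $\eta$ has maximal length among the weights of $r$, for a Euclidean norm invariant under the normaliser of $S$. So the orbit is $\{\eta\}$, and $\chi(g)=1$. Thus $M\cong r$.

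(2) Let $\mathbf V$ be the incoherent space obtained by making $V$ definite at $\tau_0$. At each place $v$, exactly one skew-hermitian space $W_v$ of dimension $n$ receives a nonzero theta lift of $\sigma_v$, or of $\xi_{\lambda,v}^\vee$ if $v\mid\infty$. It is characterised by
\[\varepsilon(1/2,\Pi_v\ot\mu_v^{-1})=\epsilon(\mathbf V_v)\,\epsilon(W_v)\]
at finite places, and the same identity holds at infinite places \cite{HKS,GI,Paul}. At infinity, $W_v$ has the signature of $\bigoplus W_i$, because the Fock model contains $\xi^\vee\supset\xi_\lambda^\vee$. Since $\prod_v\epsilon(\mathbf V_v)=-1$, the $W_v$ come from a global space if and only if $\varepsilon(\rho)=-1$. By weak approximation, such a space is an orthogonal sum of lines with the prescribed signs.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Here $X$ is projective and all $k_i$ are zero. Choose $V$, and lines $W_i$ with the CM types attached to $(a_\tau)$. Let $v$ be the place below $w$. We may assume that the embeddings inducing $w$ lie in $\Phi_0$. Fix an odd prime $\ell\neq p$ that splits completely in $E$.

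\subsubsection{A class of degree one at a CM point}
Embed $T$ in $H$ as the pointwise stabiliser of a totally positive subspace of dimension $n-1$. Its Shimura variety is a special $0$-cycle $Z$. Let $z_0$ be the point of the ball fixed by $T$. We show that $\mu_n$ can be chosen wildly ramified at all places above $\ell$, and such that
\begin{equation}\label{CM}
\int_Z\theta_n(\phi_n)\neq0\quad\text{in }H^1(E,\nu_n^{-1})\text{ for some }\phi_n.
\end{equation}

Start with any $\mu_n$. The theta forms are closed, of pure Hodge type, and not all zero, so $\bar\theta_n\neq0$. An irreducible summand of its image is infinite-dimensional at each $u\mid\ell$, by strong approximation, since characters do not contribute to $H^1$. Hence no open subgroup of $T(F_u)$ acts trivially on it. So we can choose $\phi$ with $\bar\theta_n(\phi)\neq0$, on which each $\Z_\ell^\times\subset T(F_u)$ acts by a character $\chi_u$ of conductor as large as we wish.

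The points $[z_0,h]$ with $h\in H(\A^{\infty,\ell})$ are dense in $X_K(\bC)$, and are defined over $E_\infty$. Suppose that $\theta_n(\phi)$ vanishes at all of them. Let $\mathcal A$ be the Albanese variety of a component on which $\bar\theta_n(\phi)\neq0$. The map $V_p\mathcal A\to\nu_n^{-1}$ given by $\bar\theta_n(\phi)$ then kills the Kummer classes of all differences of these points. By Faltings' theorems, some nonzero element of $\End(\mathcal A)\ot\Qpb$ factors through this map. The Kummer map is injective, so after expanding in a $\Q$-basis we get a nonzero endomorphism of $\mathcal A$ that sends all the differences to torsion points. But $\mathcal A(E_\infty)$ has finite torsion, because inert primes have bounded residue degree in $E_\infty$. This contradicts density.

So some $\theta_n(h\phi)$ has nonzero restriction to $Z$. Then $\int_Z\theta_n(h\phi)\cup\chi(\delta)\neq0$ for some character $\chi$ of $\Gamma$, which must restrict to the $\chi_u^{-1}$. Replacing $\mu_n$ by $\mu_n\chi$ gives \eqref{CM}. We now choose the other $\mu_i$ arbitrarily.

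\subsubsection{Prescribing local components}
Adjoin the data $(-W_i,\mu_i^{-1},0)$ for $i<n$, and let $\tilde\omega$ be the product of their Weil representations. Integrating the product of all $2n-1$ classes over $X_K$, with the factor $\mathrm{vol}(K)$, gives an $H(\A^\infty)$-invariant map
\[I\colon\omega\ot\tilde\omega\to H^1(E,\nu_n^{-1}).\]
Integration kills $\Fil^2$. By Proposition \ref{mod}(2) with $r=n-1$, and by \eqref{CM}, we have $I\neq0$.

At a split place $u$, we claim that the coinvariants $C_u=(\omega_u\ot\tilde\omega_u)_{H(F_u)}$ are irreducible under $\GL_{2n-1}(F_u)$. Their dual consists of the distributions on $M_{n,2n-1}(F_u)$ that transform under $H(F_u)$ by a certain character of modulus $|\det|^{n-1/2}$. An orbit of matrices of rank $j<n$ carries such a distribution only for the character $|\det|^j$. So $C_u$ is a quotient of the coinvariants of the open stratum. These are unitarily induced from a unitary character of a maximal parabolic subgroup, and are therefore irreducible \cite{Zel}.

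Let $\Sigma$ consist of $v$ and the places above $\ell$. By Proposition \ref{mod}(1), the vectors $\varsigma\in\bigotimes_{u\in\Sigma}C_u$ with $I(\varsigma\ot\omega^\Sigma\ot\tilde\omega^\Sigma)=0$ form a subrepresentation. It is proper, hence zero.

For $u\in\Sigma$ and any unitary characters $\chi_1,\dots,\chi_{n-1}$, let
\[\pi_u=(\chi_1\times\dots\times\chi_{n-1}\times\mu_{n,u}^{-1})\ot\mu_u.\]
This is a quotient of $\omega_u$, and $\pi_u^\vee$ is a quotient of $\tilde\omega_u$ \cite{Min}. So if each $\phi_u$ has nonzero image under some map $\omega_u\to\pi_u$, then
\begin{equation}\label{nz}
\Theta(\phi)\neq0\quad\text{for some }\phi=\phi^\Sigma\ot\bigotimes_{u\in\Sigma}\phi_u.
\end{equation}
At $v$, we take $\phi_v\in\sS(\Omega)$, using Lemma \ref{Omega}(1). At $u\mid\ell$, we take $\chi_1,\dots,\chi_{n-1},\mu_{n,u}^{-1}$ to be distinct and nontrivial on $1+\ell\Z_\ell$, and we take $\phi_u$ in the Bernstein component of $\pi_u$.

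\subsubsection{Localisation}
Let $K$ fix $\phi$. Consider the finitely many automorphic representations $\sigma$ in $H^\bullet(\bX_K)$ that lie in these Bernstein components. By base change \cite[Cor.~5.3]{Lab}, each has a Galois representation $r_\sigma$, compatible with $\sigma$ above $\ell$ up to semisimplification. Let $\gamma\in G_\Q$ be an element of inertia at $\ell$ with $\ell$-adic cyclotomic character $1+\ell$. It fixes $\mu_p$. Each of its conjugates lies in $G_E$, and its eigenvalues on $r_\sigma\ot\nu^{-1}$ are distinct nontrivial $\ell$-power roots of unity.

By Chebotarev and \eqref{nz}, there is a large prime $\ell'\equiv1\pmod p$, split completely in $E$, and a maximal ideal $\mathfrak m$ of the spherical Hecke algebra over $\sO$ at $\ell'$, such that:
\begin{itemize}
\item $\Theta(\phi)_{\mathfrak m}\neq0$;
\item for all $w'\mid\ell'$, the roots of $Q_{w'}$ modulo $\mathfrak m$ are distinct, and differ from $\nu(\Fr_{w'})$.
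\end{itemize}
In particular no ratio of two different roots is $\ell'$, so $\mathfrak m$ is generic. Since $p>n$ and $X$ is projective, the main theorem of \cite{YZ} says that $H^i(\bX_K,\overline{\mathbf F}_p)_{\mathfrak m}=0$ for $i\neq n-1$, at all neat levels that are hyperspecial at $\ell'$. By the congruence relation, the group in degree $n-1$, twisted by $\nu^{-1}$, has no Galois invariants. Hence $H^i(X_K,\sO/p^k\ot\nu^{-1})_{\mathfrak m}=0$ for all $i<n$ and all $k$. It follows that
\[\sN_K=H^n(X_K,\sO\ot\nu^{-1})_{\mathfrak m}=H^1\big(E,H^{n-1}(\bX_K,\sO\ot\nu^{-1})_{\mathfrak m}\big)\]
is torsion-free and $p$-adically separated. It also follows, by Hochschild--Serre, that pullback to a deeper level is injective on $\sN_K/p^k$. So $\sN=\varinjlim_{K_v}\sN_{K^vK_v}$ is torsion-free and $p$-adically separated.

\subsubsection{A congruence with supercuspidal forms}
From now on we keep only the conditions $\Theta(\phi)_{\mathfrak m}\neq0$ and $\phi_v\in\sS(\Omega)$. By linearity, we may assume that $\phi^v$ is a tensor product of $n$ vectors and that $\phi_v=\one_D$, where $D$ is a product of cosets that is small enough for Lemma \ref{Omega}(2). Apply Proposition \ref{int} to each datum, with $P=\{v\}$ and with $A$ preserving these cosets. After scaling $\phi^v$, we have
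\[c(D')=\Theta\big(\kappa(\phi^v\ot\one_{D'})\big)_{\mathfrak m}\in\sN\]
for every open compact $D'\subset D$, and $c(D)=\Theta(\phi)_{\mathfrak m}$. Choose $k$ with $c(D)\notin p^k\sN$.

Let $J=1+\varpi^s\End(\Lambda)$, with $s$ so large that $J$ fixes $\phi_v$ and $p^k\mid\varpi^s$. Let $\mathfrak d$ generate the different of $F_v$. For $z\in D$, the formula
\[\varphi_z(1+\varpi^sY)=\Tr_{F_v/\Q_p}\big(\mathfrak d^{-1}\tr(\zeta_zY)\big)\]
defines a surjective homomorphism $J\to\Z/p^k$ that is trivial on the stabiliser of $z$. So the orbit of $z$ under $\ker\varphi_z$ has $p^k$ disjoint translates under $J$, and so does a small $\ker\varphi_z$-stable neighbourhood of it. By compactness, $D$ is a finite disjoint union of sets of the form $\coprod_{h\in J/\ker\varphi_z}hD'$, with $D'$ open, compact and stable under $\ker\varphi_z$. If every $c(D')$ were fixed by $J$, then $c(D)$ would lie in $p^k\sN$. Therefore some $c(D')$ has a nonzero component on which $J$ acts by a nontrivial character factoring through $\varphi_z$.

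This component has nonzero image in $H^1(E,H^{n-1}(\bX)[\sigma]\ot\nu^{-1})$ for some $\sigma$, and $\sigma_v$ contains the character. On the last congruence subgroup where the character is nontrivial, it is given by a matrix with irreducible characteristic polynomial modulo $\varpi$. So $\sigma_v$ is supercuspidal, and all its twists have depth at least $s$ \cite{Cay}.

The base change $\Pi$ of $\sigma$ is therefore cuspidal. The representation $\rho=r(\Pi)\ot\nu^{-1}$ is irreducible, because $\WD(\rho_w)$ is, and it has the required weights. By Proposition \ref{real}(1), the projection to the $\sigma$-part is a realisation of $\rho$. Hence $H^1_\Theta(E,\rho)\neq0$. Letting $s$ grow gives infinitely many $\rho$ up to twist. When all $a_\tau=r$, we can choose the data as in Proposition \ref{mod}(2), and then some special cycle has a nonzero class.\qed

\end{document}
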